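\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{definition}[subsubsection]{Definition}

\makeatletter
\renewcommand\subsubsection{\@startsection{subsubsection}{3}{\z@}%
  {3.25ex \@plus1ex \@minus.2ex}{-1em}{\normalfont\normalsize\bfseries}}
\makeatother

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Top}{\mathrm{Top}}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Homeo}{Homeo}
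\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\CE}{CE}

\title{Pseudoisotopy Stability for Topological Manifolds\\ and Algebraic K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the stability theorem for pseudoisotopies of arbitrary compact
topological and piecewise linear manifolds: the stabilization map
$C(M)\to C(M\times I)$ is $k$-connected if $\dim M\geq 3k+13$. So far a stable
range growing with the dimension was established only for manifolds which admit
a smooth structure. As a consequence the algebraic K-theory of spaces, and with
it the Farrell--Jones Conjecture over the sphere spectrum, applies to the
automorphism groups of all topological manifolds in this range.

The proof moves the problem into a cobordism category, where the tangent bundle
can be resolved by trivial bundles. Its main steps are a disjunction theorem for
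submanifolds with free boundary and a parametrized surgery procedure which works
beyond the middle dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

Higher algebraic K-theory reaches manifold topology through pseudoisotopies.
This is the reason for extending the Farrell--Jones Conjecture from rings to
ring spectra. Ullmann \cite{U} developed controlled algebra over simplicial rings
as a step in that direction, and the extension has since been proved for large
classes of groups \cite{ELPUW,BKW}.

K-theory, however, only sees a stabilized object. For a compact manifold $M$ let
$C(M)$ be the group of homeomorphisms of $M\times I$ which are the identity on
$M\times 0\cup\partial M\times I$. Taking the product with an interval gives a map
\[
  \sigma\colon C(M)\longrightarrow C(M\times I),
\]
and Waldhausen's K-theory of $M$ computes the colimit of these maps \cite{WJR}. To
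learn something about $M$ itself one needs to know that $\sigma$ is highly
connected. Igusa's stability theorem \cite{Ig} provides this if $M$ is
\emph{smoothable}. But rigidity theory takes place in the topological category,
and there are closed aspherical manifolds which have no smooth structure, or not
even a triangulation \cite{BLW,DFL}. Our main result removes the smoothability
hypothesis.

\begin{mainthm}\label{main:stability}
  Let $k\geq 0$ and let $M$ be a compact topological manifold, possibly with
  boundary, of dimension $d\geq 3k+13$. Then $\sigma\colon C(M)\to C(M\times I)$
  is $k$-connected. The same holds for PL pseudoisotopies of compact PL manifolds.
\end{mainthm}

The range agrees with Igusa's up to an additive constant. His theorem is an input
to the proof, and we obtain nothing new for smoothable $M$.With Theorem~\ref{main:stability} the K-theoretic computations apply to all
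aspherical manifolds. We write $\Wh^{\Top}$ for the topological Whitehead spectrum.

\begin{mainthm}\label{main:aspherical}
  Let $M$ be a closed connected aspherical topological manifold with fundamental
  group $G$, and let $\dim M\geq 3i+16$.
  \begin{enumerate}
  \item If $G$ is hyperbolic, then
    $\pi_iC(M)\cong\bigoplus\pi_{i+2}\Wh^{\Top}(S^1)$, with one summand for each
    conjugacy class of maximal infinite cyclic subgroups of $G$.
  \item Suppose that $G$ satisfies the K- and L-theoretic Farrell--Jones
    Conjecture with coefficients in additive categories. Then
    $\pi_i\Homeo(M)\otimes\Q$ is isomorphic to $\mathrm{center}(G)\otimes\Q$ for
    $i=1$, and is zero for $i\geq 2$.
  \end{enumerate}
\end{mainthm}

\subsection{Results of independent interest}

\subsubsection{Disjunction with free boundary}
General position separates two submanifolds of codimension $b$ in an $n$-manifold
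only if $2b>n$. Suppose instead that their boundaries may move, that they are
discs, and that the ambient manifold has no handles of index greater than $b+1$.
Proposition~\ref{prop:disjunction} shows that they can then be separated in
families with about $b$ parameters, however large $n$ is.

\subsubsection{Surgery beyond the middle dimension}
In the cobordism category of $n$-manifolds with boundary consider the
subcategory where only handles of index at most $m$ occur.
Theorem~\ref{thm:surgery} says that its inclusion is about $m$-connected on
classifying spaces. Here $m$ may be far below $n/2$, and the tangential structure
is arbitrary.

\subsection{The idea of descent}

Every manifold is covered by smoothable open sets. This does not help directly,
since a family of pseudoisotopies need not respect any such cover. Cobordism
categories behave better. By work of Gomez-Lopez and Kupers \cite{GLK} their
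classifying spaces form a homology theory in the tangential structure. Every
tangential structure has a simplicial resolution by structures with trivial
bundle, and manifolds with trivial tangent bundle are smoothable. A connectivity
statement about cobordism categories therefore passes from the smoothable to the
general case.

It remains to locate the first nonvanishing relative homotopy group of $\sigma$ in
a cobordism category. A pseudoisotopy of the free boundary of a cobordism $W$
defines an automorphism of $W$. If the handles of $W$ have index at most about
$n/3$, the remaining automorphisms are described by homotopy theory, and do not
change when $W$ is multiplied by $I$. For such cobordisms the functor $-\times I$
thus fails to be highly connected exactly as $\sigma$ does, and we show that this
failure is visible in the homology of the classifying spaces. Surgery shows that
the restriction on the handles does not affect these homology groups.

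\subsection{Structure of this article}

Sections~\ref{sec:manifolds} and~\ref{sec:categories} contain the definitions, the
results we quote, and the statements of our intermediate results. The proofs come
afterwards. Section~\ref{sec:proofs1} treats disjunction,
Section~\ref{sec:proofs2} surgery, and Section~\ref{sec:proofs3} cobordisms of
small index. Section~\ref{sec:proofs4} combines them to prove
Theorem~\ref{main:stability}. Theorem~\ref{main:aspherical} is deduced in
Section~\ref{sec:applications}.

\subsection{Previous results}

Hatcher \cite{Ha75} stated a stability theorem for all PL manifolds. His argument
has not been accepted as complete, and later accounts assume smoothability
\cite{WW01,WJR,ELPUW}. The smooth theorem is due to Igusa \cite{Ig}. Smoothing
theory carries it over to topological and PL pseudoisotopies of smoothable
manifolds, by arguments of Burghelea--Lashof \cite{BL77} and Goodwillie. Recent
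work on the stable range \cite{KRW,GKK,LM} gives much better rational bounds for
certain manifolds, all of them smooth.

We use several ideas from elsewhere. The cobordism category of manifolds with
boundary is Genauer's \cite{Ge}, and Raptis and Steimle \cite{RS} related it to
A-theory. Varying the tangential structure in order to reduce to smoothable
manifolds is the method by which Gomez-Lopez and Kupers \cite{GLK} compute the
topological cobordism category. Our surgery follows the scheme of Galatius and
Randal-Williams \cite{GRW}, which Botvinnik and Perlmutter \cite{BP} applied to
manifolds with boundary to reach handlebodies of middle index. Comparing
handlebodies with their homotopy types goes back to Waldhausen \cite{Wald}.
Lemma~\ref{lem:push} is a relative of Hudson's embedding theorem \cite{Hu}, and its
proof is in the spirit of Rourke's embedded handle theory \cite{Ro}.

\subsection{Conventions}

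Manifolds are topological and embeddings are locally flat. Spaces of
homeomorphisms and embeddings are the usual simplicial sets, and restriction maps
are fibrations by isotopy extension \cite{EK}. The \emph{moduli space} of manifolds
with some extra data is the classifying space of the simplicial groupoid of their
locally trivial families over simplices. A map is \emph{$r$-connected} if all its
homotopy fibres are $(r-1)$-connected.

We use two facts on semi-simplicial spaces \cite{ERW}. A map which is
$(r-p)$-connected on $p$-simplices for every $p$ has $r$-connected realization.
Homotopy fibres of an augmentation can be formed before realizing.

\section{Topological manifolds and pseudoisotopies}\label{sec:manifolds}

\subsection{Basic definitions}

\subsubsection{Triads}
A \emph{triad} is a compact manifold $N$ whose boundary is the union of two
codimension zero submanifolds $\partial_0N$ and $\partial_1N$ meeting in their
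common boundary. Maps and isotopies will be fixed on $\partial_0N$. If no
decomposition is specified, then $\partial_0N=\emptyset$. A $\nu$-dimensional triad
has \emph{index $\leq p$} if $(N,\partial_1N)$ is $(\nu-p-1)$-connected.

\subsubsection{Tubes}
Let $N$ and $Z$ be triads with $\dim N-\dim Z=b$. A \emph{tube} of codimension $b$
with \emph{core} $Z$ is an embedding $D^b\times Z\to N$ under which the preimage of
$\partial_\epsilon N$ is $D^b\times\partial_\epsilon Z$ for $\epsilon=0,1$, and which
extends in the same way to a slightly larger disc. Tubes with disjoint cores can
be made disjoint by shrinking them.

\subsubsection{The obstruction groups}
Let $C'(M)$ be the group of homeomorphisms of $(M\times I)\times I$ which are the
identity on $(M\times0\cup\partial M\times I)\times I$. It contains $C(M\times I)$ as
a weakly equivalent subgroup, and $\sigma$ is the map $f\mapsto f\times\id_I$ to
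$C'(M)$. For $k\geq2$ put
\[
  A_k(M)=\pi_k\bigl(C'(M),C(M)\bigr).
\]
Extension by the identity makes $A_k$ a functor from compact $d$-manifolds and
isotopy classes of embeddings to abelian groups.

\subsection{Results we quote}

\subsubsection{Handles}\label{q:handles}
Let $\nu\geq6$ and $p\geq 3$. A $\nu$-dimensional triad $N$ has index $\leq p$ if and
only if it arises from $\partial_0N\times I$ by attaching handles of index at most
$p$. This is Wall's theorem \cite{Wall}, with the topological handle theory of
\cite[Essay~III]{KS}.

\subsubsection{Transversality}\label{q:transversality}
A neat submanifold can be made transverse to a tube by a small isotopy, relative
to any part where it is transverse already \cite[Essay~III]{KS}, \cite{Q}. In
particular it can be moved off the core if its dimension is less than the
codimension of the tube. We refer to this as general position.

We also use the following form. Let $T=D^b\times Z$ be a tube and $H$ a handle of
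index $b+e$, where $b\geq5$ and $0\leq e\leq b-3$. After an isotopy supported near
the core of $H$, and after shrinking $T$ and $H$, the set $Z\cap H$ is a disc bundle
over an $e$-manifold $\Gamma$, and $T\cap H=D^b\times(Z\cap H)$. To get this, make
$Z$ transverse to $H$, and choose a normal bundle of $\Gamma$ in the core of $H$. It
induces a normal bundle of $Z$ along $Z\cap H$, which is isotopic to the one given
by $T$. Existence and uniqueness of these normal bundles hold because the pairs
$(\Top(b+r,r),\Top(b))$ are $b$-connected \cite{RSa,St}. Here $\Top(b+r,r)$ is the
group of homeomorphisms of $\R^{b+r}$ which fix $\R^r$.

\subsubsection{Concordance embeddings}\label{q:morlet}
Let $N$ have dimension $\nu\geq6$, and let $P\subset N$ be a compact codimension zero
submanifold built from a collar on $P\cap\partial N$ with handles of index at most
$\nu-b$, where $b\geq3$. Then the space $\CE(P,N)$ of concordance embeddings is
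$(b-3)$-connected. This is a consequence of Morlet's lemma, which holds for all
topological manifolds by work of Pedersen; see \cite{BLR}, including its
appendix, and \cite{Pe}. Two standard reformulations are the following.
\begin{enumerate}
\item[(a)] Attaching handles of index $\geq b$ to $N$ induces a $(b-3)$-connected
  map on $C(-)$.
\item[(b)] The map from embeddings to block embeddings of $P$ in $N$ is
  $(b-2)$-connected.
\end{enumerate}

\subsubsection{Smoothing and triangulation}\label{q:smoothing}
For $\nu\geq5$ the space $\Top(\nu+1)/\Top(\nu)$ is $(\nu-1)$-connected. A compact
manifold of dimension at least $6$ is smoothable if its tangent microbundle is
stably trivial, or if it has index $\leq3$ \cite{KS}. For a PL manifold of dimension
at least $5$, the spaces of PL and topological pseudoisotopies are weakly
equivalent \cite{BL74}. So we only have to prove the topological case of
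Theorem~\ref{main:stability}.

\subsubsection{Igusa's theorem}\label{q:igusa}
If $M$ is a smoothable compact manifold of dimension at least $\max(2k+7,3k+4)$,
then $\sigma\colon C(M)\to C(M\times I)$ is $k$-connected \cite{Ig,BL77},
\cite[1.3.4]{WW01}.

\subsection{Disjunction}

\begin{prop}[Disjunction with free boundary]\label{prop:disjunction}
  Let $j\geq2$ and $b\geq j+4$. Let $N$ be a triad of dimension $\nu\geq j+11$ and
  index $\leq b+1$, and let $Z_1,Z_2$ be triads of dimension $\nu-b$ and index
  $\leq1$. Fix a tube $T_2\subset N$ with core $Z_2$, and an embedding of
  $D^b\times\partial_0Z_1$ in $\partial_0N\smallsetminus T_2$. In the space of tubes
  $D^b\times Z_1\to N$ which extend this embedding, the inclusion of the subspace
  of tubes missing $T_2$ is $j$-connected.
\end{prop}

\section{Cobordism categories of bounded index}\label{sec:categories}

\subsection{The cobordism category}

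\subsubsection{Definition}
A \emph{tangential structure} is a fibration $\theta\colon B\to B\Top(n)$. Let $\xi$
be the $\R^n$-bundle it classifies. A $\theta$-structure on an $n$-manifold $W$ is a
microbundle map $\tau W\to\xi$. A $\theta$-structure on an $(n-1)$-manifold $\Sigma$
is one on $\Sigma\times\R$.

The objects of $\cC_\theta$ are the compact $(n-1)$-dimensional $\theta$-manifolds,
possibly with boundary. A morphism from $\Sigma_0$ to $\Sigma_1$ is a compact
$\theta$-manifold $W$ with
\[
  \partial W=\Sigma_0\cup\partial_fW\cup\Sigma_1 ,
\]
where the \emph{free boundary} $\partial_fW$ is a cobordism from $\partial\Sigma_0$
to $\partial\Sigma_1$. The morphism space is the moduli space of such $W$, with the
two ends fixed. We regard $\cC_\theta$ as an $\infty$-category.

\subsubsection{The nerve}
A \emph{$p$-chain} is a $\theta$-manifold with $p+1$ disjoint, compact, two-sided,
neat hypersurfaces, its \emph{walls}, which cut out $p$ composable cobordisms. Only
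the germ around these cobordisms and walls is retained. The moduli spaces $X_p$ of
$p$-chains form a semi-simplicial space, whose face maps forget a wall. Its
realization is $B\cC_\theta$.

\begin{thm}[Gomez-Lopez--Kupers {\cite[Section~7]{GLK}}]\label{thm:glk}
  Let $n\geq 7$, and let $\theta'\colon B'\to B\Top(n-1)$ be the pullback of $\theta$.
  Let $P(\theta)$ be the cofibre of the canonical map of Thom spectra
  $\Sigma^{-1}MT\theta'=(B')^{-\xi}\to B^{-\xi}=MT\theta$. There is a weak
  equivalence $B\cC_\theta\simeq\Omega^{\infty-1}P(\theta)$, natural in $\theta$.
\end{thm}

\subsection{Bounding the index}

\begin{definition}
  The subcategory $\cC_\theta(\kappa,\lambda)\subset\cC_\theta$ consists of the
  objects of index $\leq\lambda$, and of the morphisms
  $W\colon\Sigma_0\to\Sigma_1$ between them which have index $\leq\kappa$ as triads
  with $\partial_0W=\Sigma_0$.
\end{definition}

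We only use this for $\kappa,\lambda\geq3$, where closure under composition is clear
from~\ref{q:handles}. Note that $\cC_\theta=\cC_\theta(n,n-1)$. By considering the
triple $(W,\partial_fW\cup\Sigma_1,\partial_fW)$ one sees that
\begin{equation}\label{eq:both-ends}
  W\text{ has index}\leq\max(\kappa,\lambda+1)\text{ as a triad with }
  \partial_0W=\Sigma_0\sqcup\Sigma_1 .
\end{equation}

\begin{thm}[Surgery]\label{thm:surgery}
  Let $j\geq2$, $n\geq j+12$ and $j+4\leq m\leq n$. For every $\theta$ the map
  $B\cC_\theta(m,m-1)\to B\cC_\theta$ is $(j+1)$-connected.
\end{thm}

\subsection{Stabilization}

Let $S\theta$ be the tangential structure in dimension $n+1$ with bundle
$\xi\oplus\R$. The product with $I$ defines a functor
$S\colon\cC_\theta\to\cC_{S\theta}$, natural in $\theta$, with
$\partial_f(SW)=\partial_fW\times I\cup W\times\partial I$. It restricts to a functor
\[
  S\colon\cA_\theta:=\cC_\theta(m,m-1)\longrightarrow
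  \cB_\theta:=\cC_{S\theta}(m,m-1).
\]
For a morphism $W$ of $\cA_\theta$ we write $\pi_*(\cB_\theta,\cA_\theta;W)$ for the
relative homotopy groups, based at $W$, of the map of morphism spaces.

\begin{thm}[Cobordisms of small index]\label{thm:small}
  Let $k\geq2$, $m\geq4$ and $n\geq2m+k+2$.
  \begin{enumerate}
  \item The functor $S\colon\cA_\theta\to\cB_\theta$ is essentially surjective, and
    surjective on path components of morphism spaces.
  \item Suppose that $\sigma$ is $(k-1)$-connected for all compact $(n-1)$-manifolds.
    Then $S$ is $k$-connected on morphism spaces, and there are isomorphisms
    \[
      A_k(\partial_fW)\cong\pi_{k+1}(\cB_\theta,\cA_\theta;W).
    \]
    Under them, composition with a morphism $W'$ on either side is induced by the
    inclusion $\partial_fW\subset\partial_f(W\cup W')$. A loop at $W$ acts through
    its monodromy on $\partial_fW$.
  \end{enumerate}
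\end{thm}

\section{Proofs I: disjunction}\label{sec:proofs1}

\subsection{Removing a tube}

\begin{lem}\label{lem:drill}
  Let $D^b\times Z$ be a tube of codimension $b\geq3$ in a $\nu$-dimensional triad
  $N$. Let $N'$ be its closed complement and $\partial'=\partial_1N\cap N'$.
  \begin{enumerate}
  \item[(a)] The pair $(N',\partial'\cup\partial D^b\times Z)$ is $r$-connected if and
    only if $(N,\partial_1N\cup Z)$ is.
  \item[(b)] If $Z$ has index $\leq e$ and $r\leq\nu-e-2$, then $(N',\partial')$ is
    $r$-connected if and only if $(N,\partial_1N)$ is.
  \end{enumerate}
\end{lem}

\begin{proof}
Since $b\geq3$, filling the tube back in does not change the fundamental groupoid of
any of these spaces. So it suffices to compare homology with local coefficients.
Part (a) is excision. For (b), the third term in the long exact sequence which
compares the two pairs is $H_{*-b}(Z,\partial_1Z)$. It vanishes for
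$*\leq\nu-e-1$.
\end{proof}

\subsection{Separating two tubes}

The next lemma has no parameters. We call a triad $Y$ a \emph{product} if
$(Y,\partial_0Y)\cong(\partial_0Y\times I,\partial_0Y\times0)$.

\begin{lem}\label{lem:push}
  Let $e\geq3$ and $b\geq e+3$. Let $N$ be a triad of index $\leq b+e$. Let
  $T_i=D^b\times Z_i$, $i=1,2$, be tubes in $N$ which are disjoint near
  $\partial_0N$, and whose cores have dimension $c\geq6$ and index $\leq e$. Then $T_1$
  is isotopic, relative to $\partial_0N$, to a tube which misses $T_2$.
\end{lem}

\begin{proof}
By isotopy extension we are free to move both tubes. We construct a codimension
zero submanifold $U'\subset N$ in which the tubes are disjoint, and outside of which
$N$, $T_1$ and $T_2$ are products. Complements are understood to be closed. Put
$\nu=b+c$.

\emph{Step 1.} By~\ref{q:handles} the core $Z_2$ is the union of a part $Z_2^-$,
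built on $\partial_0Z_2$ from handles of index $\leq e$, and a collar of
$\partial_1Z_2$. As $e<b$, general position makes $T_1$ disjoint from
$D^b\times Z_2^-$.

Regard the complement of $T_2$ as a triad with $\partial_1$-part
$\partial_1N\smallsetminus T_2$. It has index $\leq b+e$ by
Lemma~\ref{lem:drill}(b). Hence we can start with the union of $D^b\times Z_2^-$ and
a collar of $\partial_0N$, and attach handles of index $\leq b+e$ which miss $T_2$,
to obtain a submanifold $U$ whose complement is a product $V\times I$. Here
$V=V\times0$ is the frontier of $U$. The part of $T_2$ outside $U$ is a product, and
the tubes are disjoint in $U$.

Apply~\ref{q:transversality} to these handles, one after the other. Then
$T_1\cap(V\times I)$ is a tube $D^b\times Z'$, where $Z'$ arises from $Z_1$ by
successively removing neighbourhoods of submanifolds of dimension $\leq e$. So
$Z'\to Z_1$ is $(c-e-1)$-connected. The same holds for $\partial_1Z_1\to Z_1$ by
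assumption. Therefore $(Z',\partial_1Z_1)$ is $(c-e-2)$-connected, that is, $Z'$ has
index $\leq e+1$ relative to $Z'\cap V$.

\emph{Step 2.} Write $Z'$ as a collar of $Z'\cap V$, followed by handles of index
$\leq e+1$, followed by a collar of $\partial_1Z_1$. As $e+1<b$, we can move $T_2$
off these handles, relative to $V$. Let $Y\subset V\times I$ be the union of a thin
collar of $V$ and the products of these handles with $D^b$.

The complement $N''$ of $Y$ in $V\times I$ includes by a $(\nu-e-2)$-connected map.
So $(N'',V\times1)$ is $(\nu-e-3)$-connected, and $N''$ consists of a thin collar,
handles of index $\leq e+2$, and a final collar. As $e+2<b$, these handles can be
made disjoint from both tubes. Let $U'$ be the union of $U$, $Y$, the thin collar
and these handles. It has the properties announced above.

\emph{Step 3.} The complement of $U'$ is a product $V'\times I$. In it the two tubes
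are concordance embeddings of the \emph{disjoint} submanifolds $T_i\cap V'$ of $V'$.
By~\ref{q:morlet} each is isotopic, relative to $V'$, to $(T_i\cap V')\times I$. After
these isotopies the tubes are disjoint.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:disjunction}]
A space of tubes $D^b\times Z_1\to N$ fibres over a space of embeddings of
$D^b\times\partial_1Z_1$ in $\partial_1N$, and the fibres are spaces of tubes fixed
over all of $\partial Z_1$. Apply~\ref{q:morlet}(b) to base and fibres, both for $N$
and for the complement of $T_2$. We find that both spaces in the statement map to
their block analogues by $(b-2)$-connected maps. As $b-2>j$, it suffices to treat
block embeddings.

A relative homotopy class of degree $i\leq j$ is then represented by a tube
$D^b\times Z_1\times D^i\to N\times D^i$ which misses $T_2\times D^i$ near
\[
  \partial_0(N\times D^i):=\partial_0N\times D^i\cup N\times\partial D^i .
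\]
We must move it off $T_2\times D^i$, relative to this set. If $\nu-b\leq5$, general
position does this, because $i<\nu-2(\nu-b)$. Otherwise, note that $N\times D^i$ has
index $\leq b+1+i$ and that both cores have index $\leq1+i$. So
Lemma~\ref{lem:push} applies with $e=j+1$.
\end{proof}

\subsection{Embeddings of handlebodies of small index}

The following estimate is well known for smooth manifolds. We include the
argument, which is the handle splitting induction of \cite[\S1.6]{GK}, since we
need it for arbitrary topological ones. Let $P$ be a triad of the same dimension
$\nu\geq6$ as $N$, with $\partial_0P$ embedded in $\partial N$. Let $\Emb(P,N)$ be the
space of extensions to embeddings which meet $\partial N$ only there. Let
$\Bun(P,N)$ be the corresponding space of microbundle maps $\tau P\to\tau N$.

\begin{lem}\label{lem:emb}
  If $P$ has index $\leq m$, where $3\leq m\leq\nu-3$, then $\Emb(P,N)\to\Bun(P,N)$ is
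  $(\nu-2m-1)$-connected.
\end{lem}

\begin{proof}
Let $H$ be a handle of index $p\leq m$, and let $H'\subset N$ be a handle of index
$\leq m$. The map $\Emb(H,N\smallsetminus H')\to\Emb(H,N)$ is
$(\nu-m-p-1)$-connected. For block embeddings this is general position, and
\ref{q:morlet}(b) transfers it to embeddings.

We claim that $\Emb(H,N)\to\Bun(H,N)$ is $(\nu-m-p-1)$-connected as well. For $p=0$ it
is a weak equivalence. For $p>0$ cut $H$ into a $(p-1)$-handle $H_0$ and two
$p$-handles $H_\pm$. Each of $H_0\cup H_\pm$ is a collar, so has contractible spaces
of embeddings and of bundle maps. Restriction therefore gives a map
$\Emb(H,N)\to\Omega\Emb(H_0,N)$, where $\Omega$ denotes paths between two given
points. It is $(\nu-m-p-1)$-connected by the first paragraph, applied to $H_+$ and
$H_-$. Its analogue for $\Bun$ is a weak equivalence. The claim follows by induction
on $p$.

Finally induct over the handles of $P=P'\cup H$. On fibres over an embedding of
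$P'$ we get the composite
\[
  \Emb(H,N\smallsetminus P')\to\Bun(H,N\smallsetminus P')\to\Bun(H,N).
\]
Both maps are $(\nu-2m-1)$-connected, the second one because
$N\smallsetminus P'\to N$ is $(\nu-m-1)$-connected.
\end{proof}

\section{Proofs II: surgery}\label{sec:proofs2}

We prove Theorem~\ref{thm:surgery}. The inclusion
$\cC_\theta(m,m-1)\subset\cC_\theta(n,n-1)$ is a composite of inclusions of the two
forms
\begin{align}
  \cC_\theta(b-1,b-1)&\subset\cC_\theta(b,b-1), & m<b&\leq n,\label{eq:mor}\\
  \cC_\theta(b,b-1)&\subset\cC_\theta(b,b), & m\leq b&<n.\label{eq:ob}
\end{align}
We show that each of them is $(j+1)$-connected on classifying spaces. Fix one of
them, call it $\cC'\subset\cC$, and let $X'_\bullet\subset X_\bullet$ now denote the two
nerves. Put $c=n-b$. Let $D(t)\subset\R^b$ be the closed disc of radius $t$. All tubes
in this section are parametrized by $D=D(2)$.

\subsection{A deformation criterion}

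\subsubsection{Collared chains}
A \emph{collared $p$-chain} consists of disjoint closed intervals $J_0<\dots<J_p$ in
$(1,2)$ and a $\theta$-manifold
\[
  W=(\Sigma_0\times J_0)\cup W_1\cup(\Sigma_1\times J_1)\cup\dots\cup W_p\cup
  (\Sigma_p\times J_p),
\]
where each $W_i\colon\Sigma_{i-1}\to\Sigma_i$ lies in $\cC$. We call $\Sigma_i\times J_i$
the $i$th \emph{window}. For $t<t'$ in $\bigcup J_i$ the subsets $W_{\leq t}$ and
$W_{[t,t']}$ have the evident meaning. The $i$th face map forgets the $i$th window,
and for $i=0,p$ discards what lies beyond the remaining windows. Taking the walls at
the midpoints of the $J_i$ gives a levelwise weak equivalence from the moduli spaces
of collared chains to $X_\bullet$.

\subsubsection{What we have to construct}\label{sss:axioms}
In each of the two cases we will define \emph{surgery data} for a collared chain.
Let $X_{p,q}$ be the moduli space of collared $p$-chains with $q+1$ pairwise disjoint
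surgery data, and let $E_q(x)$ be its homotopy fibre over a collared chain $x$.

We will also choose a finite poset $\Lambda$ whose realization is the interval
$[0,1]$, and name its elements by their positions in this interval. For every
strictly increasing sequence $\gamma=(v_0<\dots<v_r)$ in $[p]\times\Lambda^{q+1}$ we
will define a map $R_\gamma\colon X_{p,q}\to X_r$. We need the following properties.
\begin{enumerate}
\item[(S1)] $E_0(x)$ is nonempty, and $E_q(x)\to E_0(x)^{q+1}$ is $j$-connected.
\item[(S2)] Deleting a term of $\gamma$ corresponds to a face map of $X_\bullet$. If
  $\gamma$ avoids $i\in[p]$, then $R_\gamma$ is unchanged by first applying the $i$th
  face map in the $p$-direction. If the $s$th coordinate in $\Lambda^{q+1}$ vanishes
  along $\gamma$, then $R_\gamma$ is unchanged by first forgetting the $s$th datum.
\item[(S3)] If all coordinates in $\Lambda^{q+1}$ vanish along $\gamma$, then
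  $R_\gamma$ gives the corresponding face of the underlying chain.
\item[(S4)] $R_\gamma$ takes values in $X'_r$ if the underlying chain lies in $\cC'$,
  and also if some coordinate in $\Lambda^{q+1}$ is constantly $1$ along $\gamma$.
\end{enumerate}
In both cases $R_\gamma$ will only select subspaces of one manifold $\widehat W$. So
the identifications in (S2) and (S3) are canonical, and hence coherent.

\begin{lem}\label{lem:criterion}
  Given (S1) to (S4), the map $B\cC'\to B\cC$ is $(j+1)$-connected.
\end{lem}

\begin{proof}
The semi-simplicial space $E_0(x)^{\bullet+1}$ has contractible realization. By (S1)
the map to it from $|E_\bullet(x)|$ is $(j+1)$-connected, so $|E_\bullet(x)|$ is
$j$-connected. Let $X'_{p,q}\subset X_{p,q}$ be the part over chains in $\cC'$. Both
components of the map of pairs
\[
  \epsilon\colon(|X_{\bullet,\bullet}|,|X'_{\bullet,\bullet}|)\to(|X_\bullet|,|X'_\bullet|)
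\]
are then $(j+1)$-connected. Thus $\epsilon$ is onto on relative homotopy groups in
degrees $\leq j+1$.

The order complex of $[p]\times\Lambda^{q+1}$ triangulates $\Delta^p\times[0,1]^{q+1}$.
So by (S2) the $R_\gamma$ assemble to maps
$X_{p,q}\times\Delta^p\times[0,1]^{q+1}\to|X_\bullet|$. Precompose them with
\[
  \Delta^q\times[0,1]\to[0,1]^{q+1},\qquad (y,\tau)\mapsto\tau\,y/\max_sy_s .
\]
By (S2) the results glue to a homotopy
$|X_{\bullet,\bullet}|\times[0,1]\to|X_\bullet|$. It starts at $\epsilon$ by (S3). By (S4)
it is a homotopy of pairs which ends in $|X'_\bullet|$. So $\epsilon$ is also trivial on
relative homotopy groups.
\end{proof}

\subsubsection{Heights}
In both cases $\Lambda$ has a greatest element. For $v=(i,\lambda_0,\dots,\lambda_q)$ call
the $s$th datum \emph{active} at $v$ if $\lambda_s$ is this element. If $a$ data are
active and $J_i=[\alpha,\beta]$, put
\[
  t(v)=\beta-2^{-1-a}(\beta-\alpha).
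\]
Then $v<v'$ implies $t(v)<t(v')$, and $t(v)$ is the midpoint of $J_i$ if $a=0$. We will
use $t(v)$ both as a height in $W$ and as a radius in $D$.

\subsection{Surgery on morphisms}

Consider the inclusion~\eqref{eq:mor}. We want to drill out the cocores of the
$b$-handles of each $W_i$. This is done in two stages: the handle is first pulled
down through the earlier walls, and then hollowed out.

\subsubsection{The data}
A surgery datum consists of finite disjoint unions of $c$-discs $Z^1,\dots,Z^{p+1}$, a
$\theta$-structure on each $D\times Z^i$, and for $i\leq p$ a structure preserving tube
$D\times Z^i\to W_i$ which takes $D\times\partial Z^i$ to the interior of
$\partial_fW_i$. We require that
\begin{equation}\label{eq:suff-mor}
  (W_i,\ \partial_fW_i\cup\Sigma_i\cup Z^i)\quad\text{is $c$-connected for }1\leq i\leq p.
\end{equation}
By Lemma~\ref{lem:drill}(a) this says that $W_i$ becomes a morphism of $\cC'$ if the tube
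is removed and the new boundary is declared free. Data are disjoint if their embedded
tubes are.

The face map $d_0$ discards $Z^1$. For $i>0$ the map $d_i$ unites $Z^i$ and $Z^{i+1}$,
and for $i=p$ it forgets the embedding of $D\times Z^p$. Condition~\eqref{eq:suff-mor}
is preserved because $\cC'$ is closed under composition.

\subsubsection{Property (S1)}
By~\eqref{eq:both-ends} each $W_i$ has index $\leq b$ relative to both ends. Choose a
handle decomposition, and let $Z^i$ be the union of the cocores of the $b$-handles.
Then $(W_i,\partial_fW_i\cup Z^i)$ is $c$-connected. As $(\Sigma_i,\partial\Sigma_i)$ is
$(c-1)$-connected, \eqref{eq:suff-mor} follows. So $E_0(x)$ is nonempty.

The map $E_q(x)\to E_0(x)^{q+1}$ only forgets that tubes are disjoint. Its homotopy
fibres are therefore homotopy fibres of maps from spaces of $q+1$ disjoint tubes in
the $W_i$ to spaces of $q+1$ arbitrary tubes. Dropping the disjointness condition for
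one tube at a time factors such a map into maps which are fibrewise of the form
considered in Proposition~\ref{prop:disjunction}. Hence it is $j$-connected.

\subsubsection{The maps $R_\gamma$}
Let $\Lambda$ be the poset $\{0,\frac12,1\}$ in which $\frac12$ is the greatest element and
$0$ and $1$ are incomparable. Let $Z_s$ be the union of all discs of the $s$th datum. Let
$\widehat W$ be the disjoint union of $W$ and the manifolds $D\times Z^{p+1}$ of all data.
Put
\[
  R(v)=W_{\leq t(v)}\ \cup\bigcup_{s\text{ active at }v}D(t(v))\times Z_s\ \subset\ \widehat W .
\]
Given $\gamma=(v_0<\dots<v_r)$, remove $\operatorname{int}D(1)\times Z_s$ from $\widehat W$ for
each $s$ with $\lambda_s=1$ at $v_0$. Define $R_\gamma$ to be the chain in the resulting
manifold whose walls are the frontiers of $R(v_0)\subset\dots\subset R(v_r)$.

Along $\gamma$ a coordinate can only change from $0$ or $1$ to $\frac12$, and afterwards the
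hole in question lies inside $R(v)$. So deleting initial terms of $\gamma$ does not alter
the rest of the chain. The other parts of (S2), and (S3), are immediate.

\subsubsection{Property (S4)}
The wall at $v$ is the disjoint union of some $\Sigma_i$ and copies of
$S^{b-1}\times D^c$. So it has index $\leq b-1$. Let $v<v'$ have heights $t<t'$. The tubes
beyond height $t'$ contribute separate components to the cobordism between the two
walls. Each of these is a disc with empty incoming boundary, or a cylinder, or a copy
of $S^{b-1}\times I\times D^c$ with empty incoming boundary. All have index $\leq b-1$.

The rest of the cobordism is $W_{[t,t']}$ with some tubes removed. The boundary of such a
tube is incoming if $\lambda_s=\frac12$ at $v$, and free if $\lambda_s=1$ at $v$. Let $Z$ be
the union of the cores of the second kind. By Lemma~\ref{lem:drill} the index is at
most $b$, respectively $b-1$, if
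\[
  (W_{[t,t']},\ \partial_1W_{[t,t']}\cup Z)
\]
is $(c-1)$-connected, respectively $c$-connected. Here $\partial_1$ is the union of the free
and the outgoing boundary. Adding $c$-cells to the subspace preserves either property.
The first one therefore always holds, so $R_\gamma$ maps to $X_r$. The second one holds if
the underlying chain is in $\cC'$. By~\eqref{eq:suff-mor} it also holds if some
$\lambda_s$ equals $1$.

\subsection{Surgery on objects}

Consider the inclusion~\eqref{eq:ob}, so that $c\geq1$. We want to drill out the cocores
of the $b$-handles of each $\Sigma_i$. For this they are prolonged through all later
cobordisms, where they may branch.

\subsubsection{The data}
A \emph{long core starting at $i$} is a compact $c$-manifold
\[
  Z=(Z_i\times J_i)\cup Y_{i+1}\cup(Z_{i+1}\times J_{i+1})\cup\dots\cup(Z_p\times J_p)\cup Y_{p+1}
\]
with the following properties. Each $Z_l$ is a finite disjoint union of $(c-1)$-discs,
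possibly empty, and $Z_{p+1}=\emptyset$. Each $Y_l$ is a cobordism with free boundary from
$Z_{l-1}$ to $Z_l$, and is a product as a triad with $\partial_0Y_l=Z_{l-1}$. We call
$Y_{p+1}$ the \emph{cap}. For $t\in J_l$ the part $Z_{\geq t}$ is then a product on $Z_l$.

A surgery datum consists of a long core $Z$ starting at $i$ for each $i\in[p]$, a
$\theta$-structure on each $D\times Z$, and disjoint structure preserving embeddings in $W$ of
the parts of the $D\times Z$ outside the caps. These embeddings restrict to tubes
$D\times Y_l\to W_l$ which respect the free boundaries, and on each window they are the
product of a tube $D\times Z_l\to\Sigma_l$ with $J_l$. Write $Z_{(l)}\subset\Sigma_l$ for the
union of the $Z_l$ over the long cores of the datum. We require that
\begin{equation}\label{eq:suff-ob}
  (\Sigma_l,\ \partial\Sigma_l\cup Z_{(l)})\quad\text{is $(c-1)$-connected for }0\leq l\leq p.
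\end{equation}

The face map $d_i$ forgets the $i$th window of each long core. The core starting at $i$ is
cut off so that it starts at $i+1$ and is united with the one starting there, or is
discarded if $i=p$. For $i=p$ everything beyond the window $p-1$ becomes the new cap.

\subsubsection{Property (S1)}
Consider the space of tubes in $W$ with given long cores. It fibres over the product of
the spaces of tubes in the $\Sigma_l$. The fibres are products of spaces of tubes in the
$W_l$ which are fixed at both ends. The manifold $\Sigma_l$ has index $\leq b$ and $Z_l$ has
index $\leq0$. Relative to both ends, $W_l$ has index $\leq b+1$ by~\eqref{eq:both-ends}, and
$Y_l$ has index $\leq1$, since its components are discs with disjoint discs marked in the
boundary. So Proposition~\ref{prop:disjunction} applies to base and fibres. As before,
forgetting that tubes are disjoint is a $j$-connected map.

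It remains to find one datum. By what we just showed, we may construct the long cores
separately and make them disjoint afterwards. For the one starting at $i$, let $Z_i$ be
the union of the cocores of the $b$-handles of $\Sigma_i$. This ensures~\eqref{eq:suff-ob}.

Suppose the core has been constructed up to $\Sigma_{l-1}$. The cobordism $W_l$ arises from
$\Sigma_{l-1}\times I$ by attaching handles of index $\leq b$. Their attaching spheres have
dimension $<b$, so we may assume that they miss $D\times Z_{l-1}\times I$. This gives a tube in
the triad $(W_l;\Sigma_{l-1},\partial_fW_l\cup\Sigma_l)$ whose core $Y_l$ is a product. The
submanifold $\Sigma_l$ of $\partial_fW_l\cup\Sigma_l$ is a union of handles of index $\leq b$.
By~\ref{q:transversality} with $e=0$ we can move the tube so that it meets $\Sigma_l$ in
$D\times Z_l$, where $Z_l$ is a finite union of discs. This is the induction step. At the end
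take $Y_{p+1}=Z_p\times I$.

\subsubsection{The maps $R_\gamma$}
Let $\Lambda=\{0<1\}$. Form $\widehat W$ by attaching to $W$ the manifolds $D\times Y_{p+1}$ for
all long cores of all data. For $v=(i,\lambda)$ put
\[
  R(v)=W_{\leq t(v)}\ \cup\ \bigcup_ZD(t(v))\times Z_{\geq t(v)}\ \subset\ \widehat W,
\]
where $Z$ runs through those long cores of active data which start at or before $i$. Let
$R_\gamma$ be the chain whose walls are the frontiers of $R(v_0)\subset\dots\subset R(v_r)$.
Properties (S2) and (S3) hold by construction.

\subsubsection{Property (S4)}
Write $t=t(v)$. The wall at $v$ is obtained from $\Sigma_i$ by removing the tubes
$D(t)\times Z_i$ and attaching the collars $\partial D(t)\times Z_{\geq t}$. By
Lemma~\ref{lem:drill}(a) it has index $\leq b$, respectively $\leq b-1$, if the pair
$(\Sigma_i,\partial\Sigma_i\cup\bigcup Z_i)$ is $(c-2)$-connected, respectively
$(c-1)$-connected. Adding $(c-1)$-cells to the subspace preserves either property. So the
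first one always holds. The second one holds if $\Sigma_i$ lies in $\cC'$, and
by~\eqref{eq:suff-ob} also if some datum is active.

Now let $v<v'$ have heights $t<t'$. The cobordism between the two walls is obtained from
$W_{[t,t']}$ by removing the tubes $D(t)\times Z_{[t,t']}$ which occur in $R(v)$, and by
attaching collars along parts of the outgoing boundary. The cores $Z_{[t,t']}$ are products
on their incoming ends. So the index is still $\leq b$, by Lemma~\ref{lem:drill}(b).

\medskip
Lemma~\ref{lem:criterion} now applies to~\eqref{eq:mor} and to~\eqref{eq:ob}. This proves
Theorem~\ref{thm:surgery}.\qed

\section{Proofs III: cobordisms of small index}\label{sec:proofs3}

We prove Theorem~\ref{thm:small}. In this section a cobordism is regarded as a triad whose
$\partial_0$ is the union of both ends. By~\eqref{eq:both-ends} the morphisms of $\cA_\theta$
and $\cB_\theta$ have index $\leq m$.

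\subsection{Removing one dimension}

\begin{proof}[Proof of Theorem~\ref{thm:small}(1)]
Let $N'$ be an object of $\cB_\theta$, or a morphism between objects in the image of $S$. It
is a triad of dimension $\nu+1$, where $\nu\in\{n-1,n\}$, and $\partial_0N'=V\times I$. We show
that $N'\cong N\times I$ relative to $V\times I$, where $N$ has handles of the same indices as
$N'$.

By induction we may assume that $N'$ arises from $N_0\times I$ by attaching one handle of
index $p\leq m$. The manifold $\partial_1(N_0\times I)$ is the union of $\partial_1N_0\times I$ and
two copies of $N_0$. So the inclusion of $\partial_1N_0\times I$ is $(\nu-m-1)$-connected.
Together with~\ref{q:smoothing} this shows that the derivative of the attaching map is
homotopic to the product of $\id_I$ and an element of
$\Bun(S^{p-1}\times D^{\nu-p},\partial_1N_0)$. By Lemma~\ref{lem:emb} this element comes from an
embedding $\alpha$. By the same lemma $\alpha\times\id_I$ is isotopic to the attaching map. Let
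$N$ be the result of attaching a handle to $N_0$ along $\alpha$.

Finally, $N$ is a complex of dimension $\leq m$ relative to $V$. So by~\ref{q:smoothing} the
$S\theta$-structure on $N\times I$ is homotopic, relative to $V\times I$, to the stabilization of
a $\theta$-structure on $N$.
\end{proof}

\subsection{Automorphisms}

\begin{proof}[Proof of Theorem~\ref{thm:small}(2)]
Let $W$ and $W'$ be morphisms of $\cA_\theta$ with the same ends. The space of paths from $W$
to $W'$ is the space $\Iso(W,W')$ of homeomorphisms relative to the ends, together with a
path between the two $\theta$-structures on $W$.

Let $W^-\subset W$ be the complement of an open collar of $\partial_fW$. Let $\Emb^\theta(W,W')$
be the space of elements of $\Emb(W^-,W')$ together with such a path. If embeddings are
replaced by bundle maps here, we obtain the space of maps $W\to W'$ which are fixed on the
ends and lie over $B$ up to a given homotopy. The latter space does not change under $S$.
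So Lemma~\ref{lem:emb}, in dimensions $n$ and $n+1$, shows that
\begin{equation}\label{eq:emb-stable}
  \Emb^\theta(W,W')\to\Emb^{S\theta}(SW,SW')
\end{equation}
is $(n-2m-1)$-connected, and hence $(k+1)$-connected. Here we take
$(SW)^-=W^-\times[\frac13,\frac23]$.

All triads involved have index at most their dimension minus $3$. By the $s$-cobordism
theorem an embedding of $W^-$ therefore extends to a homeomorphism $W\to W'$ if and only if
it is a simple homotopy equivalence. Let $\Emb^s\subset\Emb^\theta$ be the union of these path
components. The condition is not affected by $S$, so~\eqref{eq:emb-stable} restricts to a
$(k+1)$-connected map between the spaces $\Emb^s$. We get a map of fibre sequences
\[
  \xymatrix{
    C(\partial_fW)\ar[r]\ar[d] & \Iso(W,W')\ar[r]\ar[d]^S & \Emb^s(W,W')\ar[d]\\
    C(\partial_fSW)\ar[r] & \Iso(SW,SW')\ar[r] & \Emb^s(SW,SW'),
  }
\]
in which both fibrations are surjective.

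The left vertical map is $\sigma\colon C(\partial_fW)\to C'(\partial_fW)$, followed by the
inclusion of the homeomorphisms fixing $W^-\times I$ in those fixing only $(SW)^-$. The
quotient space of this inclusion is the space of concordance embeddings of two copies of
$W^-$ in the $n$-dimensional frontier of $(SW)^-$. By~\ref{q:morlet} it is
$(n-m-3)$-connected, and $n-m-3\geq k+1$. So the left vertical map is $(k-1)$-connected, and
its $k$th relative homotopy group is $A_k(\partial_fW)$.

As the right vertical map is $(k+1)$-connected, the same two statements hold for the middle
one. Thus $S$ is $(k-1)$-connected on all path spaces of a morphism space. Together with
part (1) this shows that $S$ is $k$-connected on morphism spaces, and the case $W'=W$ gives
the asserted isomorphism.

This isomorphism is given by extending pseudoisotopies from a collar of $\partial_fW$ by the
identity. So it is compatible with composition. It is compatible with the action of loops
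because an automorphism of $W$ can be isotoped to be a product on the collar.
\end{proof}

\section{Proofs IV: the stability theorem}\label{sec:proofs4}

\subsection{Descent in the tangential structure}

\begin{lem}\label{lem:descent}
  Let $n\geq7$. Suppose that $S\colon B\cC_\theta\to B\cC_{S\theta}$ is $r$-connected whenever the
  bundle $\xi$ is trivial. Then it is $r$-connected for every $\theta\colon B\to B\Top(n)$ with
  $B$ connected.
\end{lem}

\begin{proof}
Let $B_0\to B$ be a fibration with contractible total space. Let $B_q$ be the $(q+1)$-fold
fibre product of $B_0$ over $B$, with the induced tangential structure $\theta_q$. Its bundle
is trivial, and $|B_\bullet|\simeq B$.

Pullbacks and Thom spectra commute with realization, so $|P(\theta_\bullet)|\simeq P(\theta)$.
All these spectra are connective, since the pair $(B,B')$ in Theorem~\ref{thm:glk} is
$(n-1)$-connected by~\ref{q:smoothing}. The functor $\Omega^{\infty-1}$ commutes with
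realizations of connective spectra. Hence $|B\cC_{\theta_\bullet}|\simeq B\cC_\theta$, and likewise
for $S\theta$. Thus $S$ is the realization of a levelwise $r$-connected map.
\end{proof}

\subsection{A common target for the obstruction groups}

Let $M$ be a compact $d$-manifold. An \emph{$M$-structure} on a compact $d$-manifold $F$ is a
homotopy class of microbundle maps $\tau F\oplus\R\to\tau M\oplus\R$. We write $F^{(l)}$ for the
union of the handles of index $\leq l$ in some handle decomposition of $F$.

\begin{lem}\label{lem:rho}
  Let $k\geq2$, $l=k+3$ and $d\geq2l+2$. For every compact $d$-manifold $F$ with an $M$-structure
  there is a homomorphism $\rho_F\colon A_k(F)\to A_k(M)$. These are compatible with all
  embeddings which preserve the $M$-structures, and $\rho_F$ is onto for $F=M^{(l)}$.
\end{lem}

\begin{proof}
By~\ref{q:morlet}(a) the inclusion $F^{(l)}\subset F$ is $(k+1)$-connected on $C(-)$ and on
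$C'(-)$. So it induces an isomorphism on $A_k$. By~\ref{q:smoothing} the restriction of the
$M$-structure to $F^{(l)}$ comes from a unique class in $\pi_0\Bun(F^{(l)},M)$. By
Lemma~\ref{lem:emb} this in turn comes from a unique isotopy class of embeddings. Define
$\rho_F$ as the composite
\[
  A_k(F)\cong A_k(F^{(l)})\longrightarrow A_k(M).
\]
Given a structure preserving embedding $F\to F_1$, general position lets us isotope the image
of $F^{(l)}$ into $F_1^{(l)}$. The two resulting embeddings of $F^{(l)}$ in $M$ induce the same
$M$-structure, and so are isotopic. This proves compatibility, and also independence of the
handle decomposition. For $F=M^{(l)}$ we get the isomorphism induced by the inclusion.
\end{proof}

\subsection{Proof of Theorem~\ref{main:stability}}

The manifold $M^{(3)}$ is smoothable. Since $d\geq13$, its stabilization map is $1$-connected
by~\ref{q:igusa}. The inclusion $M^{(3)}\subset M$ is $1$-connected on $C(-)$ and $C'(-)$
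by~\ref{q:morlet}(a). Hence $\sigma$ is $1$-connected for $M$. This settles the cases $k\leq1$.

Now let $k\geq2$ and $d\geq3k+13$. By induction $\sigma$ is $(k-1)$-connected for all compact
$d$-manifolds. We have to show that $A_k(M)=0$, and may assume that $M$ is connected. Put
\[
  n=d+1,\qquad m=k+6,\qquad j=k+2 .
\]
Then Theorems~\ref{thm:surgery} and~\ref{thm:small} apply. For every $\theta$ in dimension $n$
we get a commutative square
\begin{equation}\label{eq:square}
  \vcenter{\xymatrix{
    B\cA_\theta\ar[r]\ar[d]_S & B\cC_\theta\ar[d]^S\\
    B\cB_\theta\ar[r] & B\cC_{S\theta}
  }}
\end{equation}
whose horizontal maps are $(k+3)$-connected. So one vertical map is $(k+2)$-connected if and
only if the other one is.

By Theorem~\ref{thm:small}(1) we can model $S\colon\cA_\theta\to\cB_\theta$ by a functor of
simplicially enriched categories which is the identity on the set of objects. Let $N_\bullet$
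denote the nerve in this model. Then $N_0\cA_\theta=N_0\cB_\theta$, and
$N_p\cA_\theta\to N_p\cB_\theta$ is $k$-connected for all $p$.

\subsubsection{The vertical maps are $(k+2)$-connected}
Suppose first that $\xi$ is trivial. Then the free boundary of every $\theta$-cobordism is
stably parallelizable, and hence smoothable. So $A_k(\partial_fW)=0$ for all $W$,
by~\ref{q:igusa}. By Theorem~\ref{thm:small}(2) the maps $N_p\cA_\theta\to N_p\cB_\theta$ are
$(k+1)$-connected. As the one for $p=0$ is the identity, the left vertical map
in~\eqref{eq:square} is $(k+2)$-connected. So the right one is, too.

By Lemma~\ref{lem:descent} the right vertical map is $(k+2)$-connected for every $\theta$ with
connected base. Then so is the left one, and in particular
\begin{equation}\label{eq:vanishing}
  H_{k+2}(B\cB_\theta,B\cA_\theta;\Z)=0 .
\end{equation}

\subsubsection{This homology group detects $A_k(M)$}
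Let $\theta$ be given by the bundle $\tau M\oplus\R$ over $M$. Consider the spectral sequence
\[
  E^1_{p,q}=H_q(N_p\cB_\theta,N_p\cA_\theta)\ \Longrightarrow\ H_{p+q}(B\cB_\theta,B\cA_\theta).
\]
We have $E^1_{p,q}=0$ if $p=0$ or $q\leq k$. So the group in~\eqref{eq:vanishing} is the
cokernel of $d^1\colon E^1_{2,k+1}\to E^1_{1,k+1}$.

By the relative Hurewicz theorem and Theorem~\ref{thm:small}(2), the group $E^1_{1,k+1}$ is the
direct sum, over the path components $[W]$ of $N_1\cA_\theta$, of the coinvariants of
$A_k(\partial_fW)$ under monodromy. Each $\partial_fW$ has an $M$-structure, obtained from the
$\theta$-structure and an outward collar. Monodromies preserve it. So the maps of
Lemma~\ref{lem:rho} define a homomorphism
\[
  \rho\colon E^1_{1,k+1}\longrightarrow A_k(M).
\]

The group $E^1_{2,k+1}$ is generated by the classes given by a composable pair $(W,W')$ and an
element $a$ of $A_k(\partial_fW)$ or of $A_k(\partial_fW')$. One face map sends such a class to
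zero, one sends it to $a$, and composition sends it to the image of $a$ in
$A_k(\partial_f(W\cup W'))$. The last two occur in $d^1$ with opposite signs. Hence
$\rho\circ d^1=0$ by Lemma~\ref{lem:rho}.

Finally consider $W=M^{(k+3)}\times I$ as a morphism $\emptyset\to\emptyset$. It lies in
$\cA_\theta$ because $k+3\leq m$. Its free boundary contains $M^{(k+3)}\times1$ with the
tautological $M$-structure. So $\rho$ is onto. Therefore $A_k(M)$ is a quotient of the group
in~\eqref{eq:vanishing}, and hence zero. This completes the induction.\qed

\section{Applications}\label{sec:applications}

\subsection{Algebraic K-theory of spaces}

The spectrum $\Wh^{\Top}(M)$ is the cofibre of the assembly map $M_+\wedge A(*)\to A(M)$. For
every compact topological manifold, the stable parametrized $h$-cobordism theorem \cite{WJR}
identifies $\operatorname{hocolim}_rC(M\times I^r)$ with $\Omega^{\infty+2}\Wh^{\Top}(M)$. Applying
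Theorem~\ref{main:stability} to all $M\times I^r$ gives the following.

\begin{cor}\label{cor:wh}
  For every compact topological manifold $M$ of dimension at least $3k+13$, the map
  $C(M)\to\Omega^{\infty+2}\Wh^{\Top}(M)$ is $k$-connected. In particular
  $\pi_iC(M)\cong\pi_{i+2}\Wh^{\Top}(M)$ if $\dim M\geq3i+16$.\qed
\end{cor}

In the same way, results which are formulated in terms of the topological concordance stable
range now have content for every topological manifold. An example is the description by Weiss
and Williams of block homeomorphisms modulo homeomorphisms, see \cite{WW01}.

\subsection{Aspherical manifolds}

\begin{proof}[Proof of Theorem~\ref{main:aspherical}]
For a torsionfree hyperbolic group $G$, the A-theoretic Farrell--Jones Conjecture splits
$\pi_{i+2}\Wh^{\Top}(BG)$ as the sum of the groups $\pi_{i+2}\Wh^{\Top}(BH)$, where $H$ runs through
the conjugacy classes of maximal infinite cyclic subgroups \cite{ELPUW}. So part (1) follows
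from Corollary~\ref{cor:wh}.

For part (2) we follow Farrell and Hsiang \cite{FH}. The K-theoretic conjecture gives
$M_+\wedge K(\Z)\simeq K(\Z G)$. The linearization maps $A(*)\to K(\Z)$ and $A(M)\to K(\Z G)$ are
rational equivalences. So $\Wh^{\Top}(M)$ is rationally trivial. By Corollary~\ref{cor:wh} the
groups $\pi_qC(M\times I^p)$ are torsion for all $q\leq i$ and $p\geq0$. Hatcher's spectral
sequence \cite{Ha78}
\[
  E^1_{p,q}=\pi_qC(M\times I^p)\ \Longrightarrow\
  \pi_{p+q+1}\bigl(\widetilde{\Homeo}(M)/\Homeo(M)\bigr)
\]
then shows that the map from $\Homeo(M)$ to the block homeomorphism group
$\widetilde{\Homeo}(M)$ is a rational isomorphism on $\pi_i$.

By the K- and L-theoretic conjectures, the structure sets of $M\times D^r$ relative to the
boundary are trivial for all $r$. So $\pi_i\widetilde{\Homeo}(M)$ is the $i$th homotopy group of the
space of homotopy automorphisms of $BG$. This is the center of $G$ for $i=1$, and zero for
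$i\geq2$.
\end{proof}

\begin{thebibliography}{ELPUW}

\bibitem[BLW]{BLW} A.~Bartels, W.~L\"uck and S.~Weinberger, On hyperbolic groups with spheres as
boundary, \emph{J. Differential Geom.} 86 (2010).

\bibitem[BP]{BP} B.~Botvinnik and N.~Perlmutter, Stable moduli spaces of high-dimensional
handlebodies, \emph{J. Topol.} 10 (2017).

\bibitem[BKW]{BKW} U.~Bunke, D.~Kasprowski and C.~Winges, On the Farrell--Jones conjecture for
localising invariants, arXiv:2111.02490.

\bibitem[BL74]{BL74} D.~Burghelea and R.~Lashof, The homotopy type of the space of
diffeomorphisms I, II, \emph{Trans. Amer. Math. Soc.} 196 (1974).

\bibitem[BL77]{BL77} D.~Burghelea and R.~Lashof, Stability of concordances and the suspension
homomorphism, \emph{Ann. of Math.} 105 (1977).

\bibitem[BLR]{BLR} D.~Burghelea, R.~Lashof and M.~Rothenberg, \emph{Groups of automorphisms of
manifolds}, with an appendix by E.~Pedersen, Lecture Notes in Math. 473, Springer, 1975.

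\bibitem[DFL]{DFL} M.~Davis, J.~Fowler and J.-F.~Lafont, Aspherical manifolds that cannot be
triangulated, \emph{Algebr. Geom. Topol.} 14 (2014).

\bibitem[ERW]{ERW} J.~Ebert and O.~Randal-Williams, Semisimplicial spaces, \emph{Algebr. Geom.
Topol.} 19 (2019).

\bibitem[EK]{EK} R.~Edwards and R.~Kirby, Deformations of spaces of imbeddings, \emph{Ann. of
Math.} 93 (1971).

\bibitem[ELPUW]{ELPUW} N.-E.~Enkelmann, W.~L\"uck, M.~Pieper, M.~Ullmann and C.~Winges, On the
Farrell--Jones conjecture for Waldhausen's A-theory, \emph{Geom. Topol.} 22 (2018).

\bibitem[FH]{FH} F.~T.~Farrell and W.-C.~Hsiang, On the rational homotopy groups of the
diffeomorphism groups of discs, spheres and aspherical manifolds, \emph{Proc. Sympos. Pure
Math.} 32, part~1 (1978).

\bibitem[GRW]{GRW} S.~Galatius and O.~Randal-Williams, Stable moduli spaces of high-dimensional
manifolds, \emph{Acta Math.} 212 (2014).

\bibitem[Ge]{Ge} J.~Genauer, Cobordism categories of manifolds with corners, \emph{Trans. Amer.
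Math. Soc.} 364 (2012).

\bibitem[GLK]{GLK} M.~Gomez-Lopez and A.~Kupers, The homotopy type of the topological cobordism
category, \emph{Doc. Math.} 27 (2022); arXiv:1810.05277.

\bibitem[GK]{GK} T.~Goodwillie and J.~Klein, Multiple disjunction for spaces of smooth
embeddings, \emph{J. Topol.} 8 (2015).

\bibitem[GKK]{GKK} T.~Goodwillie, M.~Krannich and A.~Kupers, Stability of concordance
embeddings, arXiv:2207.13216.

\bibitem[Ha75]{Ha75} A.~Hatcher, Higher simple homotopy theory, \emph{Ann. of Math.} 102 (1975).

\bibitem[Ha78]{Ha78} A.~Hatcher, Concordance spaces, higher simple-homotopy theory, and
applications, \emph{Proc. Sympos. Pure Math.} 32, part~1 (1978).

\bibitem[Hu]{Hu} J.~F.~P.~Hudson, Embeddings of bounded manifolds, \emph{Proc. Cambridge Philos.
Soc.} 72 (1972).

\bibitem[Ig]{Ig} K.~Igusa, The stability theorem for smooth pseudoisotopies, \emph{K-Theory} 2
(1988).

\bibitem[KS]{KS} R.~Kirby and L.~Siebenmann, \emph{Foundational essays on topological manifolds,
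smoothings, and triangulations}, Ann. of Math. Studies 88, 1977.

\bibitem[KRW]{KRW} M.~Krannich and O.~Randal-Williams, Diffeomorphisms of discs and the second
Weiss derivative, arXiv:2109.03500.

\bibitem[LM]{LM} J.~Lobo Fernandes and S.~Mu\~noz-Ech\'aniz, Diffeomorphism groups of solid tori and
the rational pseudoisotopy stable range, arXiv:2602.08140.

\bibitem[Pe]{Pe} E.~K.~Pedersen, Topological concordances, \emph{Invent. Math.} 38 (1977).

\bibitem[Q]{Q} F.~Quinn, Topological transversality holds in all dimensions, \emph{Bull. Amer.
Math. Soc.} 18 (1988).

\bibitem[RS]{RS} G.~Raptis and W.~Steimle, On the map of B\"okstedt--Madsen from the cobordism
category to A-theory, \emph{Algebr. Geom. Topol.} 14 (2014).

\bibitem[Ro]{Ro} C.~Rourke, Embedded handle theory, concordance and isotopy, in \emph{Topology of
manifolds}, Markham, 1970.

\bibitem[RSa]{RSa} C.~Rourke and B.~Sanderson, On topological neighbourhoods, \emph{Compositio
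Math.} 22 (1970).

\bibitem[St]{St} R.~Stern, On topological and piecewise linear vector fields, \emph{Topology} 14
(1975).

\bibitem[U]{U} M.~Ullmann, Controlled algebra for simplicial rings and algebraic K-theory, arXiv
preprint, 2014.

\bibitem[Wd]{Wald} F.~Waldhausen, Algebraic K-theory of spaces, a manifold approach, in
\emph{Current trends in algebraic topology}, CMS Conf. Proc. 2, 1982.

\bibitem[WJR]{WJR} F.~Waldhausen, B.~Jahren and J.~Rognes, \emph{Spaces of PL manifolds and
categories of simple maps}, Ann. of Math. Studies 186, 2013.

\bibitem[Wa]{Wall} C.~T.~C.~Wall, Geometrical connectivity I, \emph{J. London Math. Soc.} (2) 3
(1971).

\bibitem[WW]{WW01} M.~Weiss and B.~Williams, Automorphisms of manifolds, in \emph{Surveys on
surgery theory}, vol.~2, Ann. of Math. Studies 149, 2001.

\end{thebibliography}
\end{document}
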